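\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathsf m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
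\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Non-escaping sets in non-conformal systems]{Non-Escaping Sets\\ in Non-Conformal Dynamical Systems\\ and the Largest Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a conformal expanding system, the orbits that avoid a small ball form a set whose Hausdorff dimension is known to first order in the measure of the ball. The proofs rest on Bowen's formula, which is not available without conformality.

We obtain the first order term with no assumption of conformality, linearity or domination among the expanding directions. The loss of dimension is asymptotic to the measure of the hole, corrected for short returns, divided by the largest Lyapunov exponent. This is proved for uniformly expanding laminations whose leaves equidistribute exponentially fast. The main step shows that a small hole removes nearly the same proportion of most curves that expand at the maximal rate.

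The result applies to all $C^2$ expanding maps of closed manifolds and to the geodesic flows of all closed negatively curved manifolds, at every centre, and to all transitive $C^2$ Anosov diffeomorphisms, at almost every centre. For diagonal flows on irreducible quotients of semisimple Lie groups, compact or not, it answers a question of Kleinbock and Mirzadeh on small balls. It also extends the asymptotic formula of Hensley and Simmons for badly approximable matrices to arbitrary weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a map $f:X\to X$ of a metric space and a small set $H\subset X$, called the hole. The points whose orbits never fall into the hole form the \emph{non-escaping set}
$$
K(H):=\{x\in X: f^n(x)\notin H\ \text{ for all } n\ge0\}.
$$
When $H$ is a ball $B(z,r)$ we write $K_z(r)$. In a chaotic system this set has measure zero, but its Hausdorff dimension approaches that of $X$ as $r\to0$. The problem is to find the rate.

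For conformal systems the answer is known. Bunimovich and Yurchenko \cite{BY} and Keller and Liverani \cite{KL} found that the escape rate through $B(z,r)$ is asymptotic to $\theta(z)$ times the measure of the ball, where $\theta(z)=1$ unless $z$ is periodic. Ferguson and Pollicott \cite{FP} proved that for a conformal repeller $J$
\begin{equation}\label{conf}
\lim_{r\to0}\frac{\HD(J)-\HD(K_z(r))}{\mu(B(z,r))}=\frac{\theta(z)}{\chi},
\end{equation}
where $\mu$ is the measure of maximal dimension and $\chi$ is its Lyapunov exponent. Pollicott and Urba\'nski \cite{PU} carried this theory, under hypotheses on the centre, to countable conformal graph directed Markov systems and to classes of interval, rational and meromorphic maps. In all these cases the dimension is read off from the leading eigenvalue of a transfer operator, and one perturbs that eigenvalue.

Without conformality there is no general formula for the dimension of an invariant set, and the escape rate does not determine it. For the map $(x,y)\mapsto(2x,3y)$ of the torus, a typical thin strip $I\times\R/\Z$ of area $a$ lowers the dimension by about $a/\log2$, while a strip $\R/\Z\times I$ of the same area lowers it by about $a/\log3$.

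That the dimension tends to the full value was proved by Urba\'nski \cite{Ur} for expanding and Anosov systems (see also \cite{Do1}) and by Kleinbock \cite{Kl} for homogeneous flows. Ferguson, Jordan and Rams \cite{FJR} studied the rate for Bedford--McMullen carpets, where explicit dimension formulas exist. Hunt, Ott and Yorke \cite{HOY} gave a heuristic formula for the information dimension of non-escaping sets of typical systems. For slow escape it predicts that $\chi$ should be replaced by the largest Lyapunov exponent. For homogeneous flows, Kadyrov \cite{Ka} and Kleinbock and Mirzadeh \cite{KMi1,KMi2} bounded the codimension from below, with the loss of a logarithm. Kleinbock and Mirzadeh asked at the end of \cite{KMi1} whether the codimension is asymptotic to a multiple of the measure of the hole, for small balls and for cusp neighbourhoods. They raised the question for expanding maps too.

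In this paper we prove a non-conformal version of \eqref{conf}. The hypotheses of the general theorem are listed in Sections~\ref{sec:lam} and~\ref{sec:holes}. For a hole $H$ put
\begin{equation}\label{Hstar}
L:=\lceil(\log\mu(H))^2\rceil,\qquad
H_*:=H\setminus\bigcup_{j=1}^Lf^{-j}(H),\qquad
K^\infty(H):=\bigcup_{n\ge0}f^{-n}(K(H)).
\end{equation}
Thus $H_*$ records the last visit in each cluster of visits to $H$, as in O'Brien's formula \cite{OB} for the extremal index.

\begin{thm}\label{main}
Let $(X,f,\mu)$ be an equidistributing expanding lamination with leaves of dimension $d$ and largest Lyapunov exponent $\lambda$. Let $H=H_r$ be an admissible family of holes. Then for every leaf $W$
$$
\lim_{r\to0}\frac{d-\HD(K^\infty(H)\cap W)}{\mu(H_*)}=\frac1\lambda .
$$
If the system is smooth, then also
$$
\lim_{r\to0}\frac{\dim X-\HD(K(H))}{\mu(H_*)}=\frac1\lambda .
$$
\end{thm}

We turn to the applications. Manifolds are connected and Riemannian. For an invertible linear map $P$ of a Euclidean space with unit ball $B$, let
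$$
\Theta(P):=\frac{\vol\{w\in B:P^kw\notin B\text{ for all }k\ge1\}}{\vol B}.
$$
If $P$ has an eigenvalue of modulus greater than $1$, then almost every $w\in B$ has a last visit to $B$, so $\Theta(P)>0$. If $P^{-1}B\subset B$, then $\Theta(P)=1-|\det P|^{-1}$. For a smooth map $f$ we set $\theta(z):=\Theta(D_zf^p)$ if $z$ has prime period $p$, and $\theta(z):=1$ if $z$ is not periodic.

\begin{thm}\label{t:exp}
Let $T$ be a $C^2$ expanding map of a closed manifold $\cM$. Let $\mu$ be its absolutely continuous invariant probability measure and $\lambda$ the largest Lyapunov exponent of $\mu$. Then for every $z\in\cM$
$$
\lim_{r\to0}\frac{\dim\cM-\HD(K_z(r))}{\mu(B(z,r))}=\frac{\theta(z)}\lambda .
$$
\end{thm}

\begin{thm}\label{t:anosov}
Let $f$ be a transitive $C^2$ Anosov diffeomorphism of a closed manifold $\cM$. Let $\mu$ be its SRB measure and $\lambda$ the largest Lyapunov exponent of $\mu$. Then for $\mu$--a.e.\ $z$
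$$
\lim_{r\to0}\frac{\dim\cM-\HD(K_z(r))}{\mu(B(z,r))}=\frac1\lambda .
$$
\end{thm}

For flows, the measure of the hole is replaced by the flux into it. Let $\omega_k$ be the volume of the unit ball of $\R^k$.

\begin{thm}\label{t:geo}
Let $\cM$ be a smooth closed negatively curved manifold of dimension $n\ge2$, and let $\lambda$ be the largest Lyapunov exponent of the Liouville measure. Let $E_z(r)\subset T^1\cM$ be the set of unit vectors whose geodesic rays miss $B(z,r)$. Then for every $z\in\cM$
$$
\lim_{r\to0}\frac{2n-1-\HD(E_z(r))}{r^{n-1}}=\frac{\omega_{n-1}}{\lambda\vol(\cM)} .
$$
\end{thm}

The next theorem answers the question of \cite{KMi1} for balls. The expectation stated there is correct in discrete time, and has to be modified by a factor of $r$ in continuous time.

\begin{thm}\label{t:hom}
Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, with Lie algebra $\mathfrak g$ and a right invariant Riemannian metric. Let $\Gamma$ be an irreducible lattice, $X=G/\Gamma$, $n=\dim X$, and let $\mu$ be the Haar probability measure. Let $g_t=\exp(tY)$, where $\ad Y\neq0$ is diagonalizable over $\R$ with largest eigenvalue $\lambda$. Fix any $z\in X$.
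\begin{itemize}
\item[(a)] For the map $g_1$,
$$
\lim_{r\to0}\frac{n-\HD(K_z(r))}{\mu(B(z,r))}=\frac{\theta(z)}\lambda .
$$
\item[(b)] For the flow,
$$
\lim_{r\to0}\frac{n-\HD\{x:g_tx\notin B(z,r)\text{ for all }t\ge0\}}{r^{n-1}}
=\frac{\theta'(z)\,|Y|\,\omega_{n-1}}{\lambda\vol(X)} .
$$
Here $\theta'(z)=1$ if $z$ is not periodic for the flow. If $z$ has least period $p$, then $\theta'(z)=\Theta(P)$, where $P$ is the map induced by $\Ad g_p$ on $\mathfrak g/\R Y$.
\end{itemize}
\end{thm}

Our last application is to Diophantine approximation. Fix weights $\alpha_1\ge\dots\ge\alpha_m>0$ and $\beta_1\ge\dots\ge\beta_n>0$ with $\sum\alpha_i=\sum\beta_j=1$. Put $|u|_\alpha=\max|u_i|^{1/\alpha_i}$ and $|v|_\beta=\max|v_j|^{1/\beta_j}$. Let $\Bad_{\alpha,\beta}(c)$ be the set of real $m\times n$ matrices $A$ such that
$$
|Aq+p|_\alpha\,|q|_\beta\ge c\qquad\text{for all }p\in\Z^m,\ q\in\Z^n\setminus\{0\}.
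$$
Hensley \cite{He} proved that for $m=n=1$ the codimension of this set is asymptotic to $6c/\pi^2$. Simmons \cite{Si} found the asymptotics for all $m,n$ with equal weights, which is the conformal case. For general weights, Kleinbock and Mirzadeh \cite{KMi1} showed that the codimension is at least a multiple of $c/\log(1/c)$, and remarked that the method of \cite{Si} does not seem to extend.

\begin{thm}\label{t:bad}
For $m+n\ge3$ and all weights,
$$
\lim_{c\to0}\frac{mn-\HD(\Bad_{\alpha,\beta}(c))}{c}=\frac{2^{m+n-1}}{\zeta(m+n)\,(\alpha_1+\beta_1)} .
$$
The same holds if finitely many exceptional pairs $(p,q)$ are allowed.
\end{thm}

All upper bounds are proved for the box dimension of bounded pieces of $K(H)$, so the theorems hold for packing dimension as well. We do not treat every centre for Anosov diffeomorphisms, nor cusp neighbourhoods other than those underlying Theorem~\ref{t:bad}.

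Let us describe the proof. As in \cite{Si}, time is cut into blocks during each of which a small fixed proportion $\tau$ of the mass escapes. The upper bound comes from the volume of a neighbourhood of $K(H)$; compare \cite{SW}. Excursions to infinity are controlled by a weight in the spirit of \cite{EMM}.

The lower bound is the main difficulty. In the language of Ledrappier and Young \cite{LY}, one must show that almost all the entropy is lost in the fastest direction, where it costs the least dimension. That direction is in general only measurable, and $K(H)$ is a null set. We therefore fix a family of parallel lines in one leaf and build a Cantor set in $K^\infty(H)$ on which these lines grow at nearly the maximal rate. Growth is passed from block to block, as in the avalanche principle of \cite{GS}. We then spread each visit to the hole along its line. This keeps the mass on each line, but makes the variance small. It follows that most lines lose the proportion $\tau$ in each block. So, once a small ball has been stretched to unit length in one direction, it loses mass at the same rate as the whole Cantor set, and later blocks cost almost no dimension.

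Part~1 contains the setting, Part~2 the proof of Theorem~\ref{main}, and Part~3 the applications.

\part{Expanding Laminations and Small Holes}

\section{Expanding Laminations; Preliminaries}\label{sec:lam}

Let $f$ be a bi-Lipschitz homeomorphism of a complete separable metric space $X$, preserving an ergodic Borel probability measure $\mu$. Fix $x_0\in X$ and put $h(x):=\dist(x,x_0)$. We write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$ and $Y^{[t]}=\{x:\dist(x,Y)\le t\}$. The norm $\|\varphi\|$ of a function is the sum of its supremum norm and its Lipschitz constant.

\begin{dfn}
We call $(X,f,\mu)$ an \emph{equidistributing expanding lamination} if the following hold, with positive constants $\sigma,\gamma,A,C$.
\begin{itemize}
\item[(S1)] $X$ is partitioned into leaves, permuted by $f$. They are complete connected Riemannian $d$-manifolds whose inclusions in $X$ are uniformly Lipschitz. We always replace a leaf by its universal cover. Every leaf ball of some fixed radius lies in a chart in which the metric tensor is uniformly Lipschitz and uniformly comparable to the Euclidean one. In these charts the transition maps and $f^{\pm1}$ are uniformly $C^2$. Finally, $|Df\,v|\ge e^\sigma|v|$ on the tangent bundle $TW$ of the leaves.

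\item[(S2)] Let $\lambda$ be the largest Lyapunov exponent of $Df|_{TW}$ for $\mu$. We are given an invariant subbundle $\cE\subset TW$, uniformly $C^1$ along leaves, on which the largest exponent is also $\lambda$. The bundle $TW$ embeds isometrically in a trivial Euclidean bundle, in such a way that the orthogonal projections onto $T_xW$ and $\cE_x$, and the map $D_xf|_{T_xW}$, are uniformly H\"older in $x\in X$.

\item[(S3)] The function $\dist(x,fx)$ is bounded, and $\mu(h>u)\le Ce^{-\gamma u}$.

\item[(S4)] Let $W$ be the leaf through $x$, let $g$ be a Lipschitz function on $W$ supported in the unit ball about $x$, and let $\varphi$ be a bounded Lipschitz function on $X$. Then for $n\ge0$
$$
\Big|\int_Wg\cdot\varphi\circ f^n\,d\vol_W-\int_Wg\,d\vol_W\int\varphi\,d\mu\Big|\le Ce^{Ah(x)-\gamma n}\|g\|\,\|\varphi\| .
$$
\end{itemize}
The system is \emph{smooth} if, in addition, $f$ is a diffeomorphism of a Riemannian manifold $X$, each $\log\|D_xf^q\|$ is uniformly continuous, $\lambda$ is the largest exponent on $TX$, and the leaves, with the induced metric, form a foliation for which the volume of $X$ has conditional densities locally bounded above and below.
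\end{dfn}

One may always take $\cE=TW$. A smaller bundle weakens the hypotheses on the holes.

Fix a leaf $W$. For $n\in\Z$ let $d_n(x,y)$ be the leaf distance between $f^nx$ and $f^ny$. Then $e^\sigma d_n\le d_{n+1}\le Cd_n$. With $\mathcal J$ the leafwise Jacobian of $f$ and $x_1\in W$ fixed, put
$$
d\m(y):=\prod_{i\ge1}\frac{\mathcal J(f^{-i}x_1)}{\mathcal J(f^{-i}y)}\,d\vol_W(y).
$$
For each $n\in\Z$, the density of $f^n_*\m$ is a multiple of a product of the same form. Its logarithm is therefore Lipschitz, uniformly in $n$ and $W$.

The following partitions take the place of Markov partitions.

\begin{lem}\label{cells}
There are families $\cQ_n$, $n\ge0$, of compact subsets of $W$, called cells, with these properties. The constant $C$ does not depend on $W$.
\begin{itemize}
\item[(a)] The cells of $\cQ_n$ cover $W$ and overlap in null sets. Each is a finite union of cells of $\cQ_{n+1}$.
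\item[(b)] Each $Q\in\cQ_n$ has $d_n$-diameter at most $C$ and contains a $d_n$-ball of radius $1/C$.
\item[(c)] $\m\{x\in Q:d_n(x,W\setminus Q)\le t\}\le Ct^{1/C}\m(Q)$ for $Q\in\cQ_n$ and $t>0$.
\end{itemize}
\end{lem}

\begin{proof}
The function $\varrho(x,y)=\inf\{e^{-n}:n\in\Z,\ d_n(x,y)<1\}$ is a quasi-metric. Its balls are unit balls of the metrics $d_n$. By (S1) and the preceding remark, $\m$ is doubling for $\varrho$, with a uniform constant.

On such a space, Christ's theorem \cite[Theorem 11]{Ch} gives $\delta_1\in(0,1)$ and nested partitions, modulo null sets, into open cubes. A cube of generation $k$ has diameter at most $C\delta_1^k$ and contains a ball of radius $\delta_1^k/C$. Its points within $t\delta_1^k$ of its complement have relative measure at most $Ct^{1/C}$. All constants depend only on the quasi-metric and doubling constants. Let $\cQ_n$ consist of the closures of the cubes of the first generation $k$ with $\delta_1^k\le e^{-n}$.
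\end{proof}

We write $\Pb(\cdot\,|Q)$ and $\E(\cdot\,|Q)$ for the normalized restriction of $\m$ to $Q$ and its integral. The \emph{height} of $Q\in\cQ_n$ is $h_n(Q):=\min_Qh\circ f^n$.

\begin{lem}
After decreasing $\gamma$, we have for all $Q\in\cQ_n$ and $j\ge0$
\begin{equation}\label{eq1}
\Big|\E(\varphi\circ f^{n+j}|Q)-\int\varphi\,d\mu\Big|\le C\|\varphi\|e^{Ah_n(Q)-\gamma j}.
\end{equation}
Consequently, for every Borel set $Y$ and $0<t\le1$,
\begin{equation}\label{eq2}
\begin{aligned}
\Pb(f^{n+j}\in Y\,|Q)&\le\mu(Y^{[t]})+Ct^{-1}e^{Ah_n(Q)-\gamma j},\\
\Pb(f^{n+j}\in Y^{[t]}\,|Q)&\ge\mu(Y)-Ct^{-1}e^{Ah_n(Q)-\gamma j}.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Replace $\one_Q$ by $\min\{1,e^{\gamma j/2}d_n(\cdot,W\setminus Q)\}$. By Lemma~\ref{cells}(c) the error is exponentially small in $j$. Push forward by $f^n$, split into boundedly many functions supported in unit balls, and apply (S4). This gives \eqref{eq1}. For \eqref{eq2} take $\varphi=\max\{0,1-\dist(\cdot,Y)/t\}$.
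\end{proof}

A \emph{majorant} is a bounded Lipschitz function $\psi\ge\sigma$ on $X$ such that
$$
\|D_xf^n|_{TW}\|\le C_\psi e^{S_n\psi(x)}\qquad\text{for all }x\in X,\ n\ge0 .
$$
There are majorants with $\int\psi\,d\mu$ arbitrarily close to $\lambda$ and with uniformly bounded supremum. Indeed, approximate $q^{-1}\log\|D_xf^q|_{TW}\|$ from above by a Lipschitz function, with $q$ large. The inequality follows by cutting $[0,n)$ into intervals of length $q$ in each of the $q$ possible ways and averaging. In the smooth case the same can be done on $TX$. Note that $S_n\psi$ has bounded oscillation on sets of bounded $d_n$-diameter.

Fix a majorant $\psi$ with $\int\psi\,d\mu<\lambda+\sigma/4$. For $0\ne v\in T_xW$ write $v_i=D_xf^iv$, and define
$$
\Gamma_v(i,j):=e^{S_{j-i}\psi(f^ix)-\sigma(j-i)/2}\,\frac{|v_i|}{|v_j|}\quad(i\le j),\qquad
R_n(v):=\max_{0\le i\le n}\Gamma_v(i,n)\ge1 .
$$
We have $\Gamma_v(l,i)\Gamma_v(i,n)=\Gamma_v(l,n)$ and $\Gamma_v(i,n)\ge C^{-1}e^{-\sigma(n-i)/2}$. Hence
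\begin{equation}\label{Rback}
R_i(v)\le Ce^{\sigma(n-i)/2}R_n(v)\qquad(0\le i\le n).
\end{equation}
For $\mu$--a.e.\ $x$ let $\cE^1_x\subset\cE_x$ be the Oseledets space of the exponent $\lambda$, and put
$$
R(x):=\sup\{\Gamma_v(-n,0):n\ge0,\ 0\ne v\in\cE^1_x\}.
$$
By the theorems of Birkhoff and Oseledets, $R$ is finite almost everywhere.

The next lemma is our substitute for bounded distortion.

\begin{lem}\label{dist}
Let $0\neq v\in T_xW$ and $w\in T_yW$ satisfy $|w-v|\le Cd_0(x,y)|v|$ in a chart. If $t:=d_n(x,y)R_n(v)$ is less than a small constant, then in charts
$$
|w_i-v_i|\le Ct|v_i|\quad(0\le i\le n),\qquad\text{and}\qquad R_n(w)\le CR_n(v).
$$
\end{lem}

\begin{proof}
In charts along the orbit of $x$,
$$
w_n-v_n=D_yf^n(w-v)+\sum_{i<n}D_{f^{i+1}y}f^{n-i-1}\big(D_{f^iy}f-D_{f^ix}f\big)v_i .
$$
Since $Df$ is Lipschitz along leaves and $d_i\le e^{-\sigma(n-i)}d_n$, we get
$$
|w_n-v_n|\le Cd_n(x,y)\sum_{i\le n}e^{S_{n-i}\psi(f^ix)-\sigma(n-i)}|v_i|\le Cd_n(x,y)R_n(v)|v_n| .
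$$
Apply this with $i$ in place of $n$ and use \eqref{Rback}. This proves the first assertion. It implies that $|w_i|$ and $|v_i|$ are comparable, and the second assertion follows.
\end{proof}

\section{Admissible Holes; Definition and First Estimates}\label{sec:holes}

Let $H=H_r$ be Borel sets of positive measure with $\mu(H)\to0$ as $r\to0$. With $L$ and $H_*$ as in \eqref{Hstar}, write
$$
a:=\mu(H),\qquad b:=\mu(H_*),\qquad \partial_tH:=H^{[t]}\cap(X\setminus H)^{[t]} .
$$

\begin{dfn}
The family is \emph{admissible} if, for some $\kappa\in(0,1)$ and all small $r$, the following hold.
\begin{itemize}
\item[(H1)] $\mu(\partial_tH)\le Ct^\kappa$ for all $0<t\le1$.
\item[(H2)] $b\ge\kappa a$.
\item[(H3)] There is a Borel set $H_\flat\subset H$ with $\mu(H\setminus H_\flat)=o(a)$ and the following property. If a unit speed $C^1$ curve in a leaf is tangent to $\cE$, has length at most $\kappa$, and its velocity in a chart varies by at most $\kappa$, then it spends time at most $a^{2\kappa}$ within distance $a^{1/\kappa}$ of $H_\flat$.
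\item[(H4)] $\mu(H\cap\{R>|\log a|\})=o(a)$.
\end{itemize}
\end{dfn}

Condition (H3) excludes the strip $I\times\R/\Z$ of the introduction.

Until the end of Part~2 we fix an admissible family and a small number $\tau>0$, and we put
$$
M:=L^3,\qquad\delta:=e^{-L^2},\qquad N:=\lfloor\tau/b\rfloor .
$$
Thus $M$ is a power of $|\log a|$, the number $\delta$ is smaller than every power of $a$, and $Na\le C\tau$. Constants $C$ do not depend on $\tau$, $r$, the leaf or the cell. Constants $C'$ may depend on $\tau$ and $r$. The symbol $o(1)$ refers to $r\to0$ with $\tau$ fixed, and is uniform in leaves and cells. We always assume that $r$ is small in terms of $\tau$.

If $x\in\partial_{5\delta}H_*$, then $f^jx\in\partial_{C^L\delta}H$ for some $0\le j\le L$. So $\mu(\partial_{5\delta}H_*)=o(a)$ by (H1). Define
$$
H_0:=\big((H_\flat\cap H_*)\setminus\partial_{5\delta}H_*\big)^{[\delta]} .
$$
Then $H_0^{[3\delta]}\subset H_*$, and the curves in (H3) spend time at most $a^{2\kappa}$ in $H_0$. Call a cell \emph{low} if its height is at most $L$.

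\begin{lem}\label{moments}
Let $Q\in\cQ_n$ be low and let $n+M\le i<j$.
\begin{itemize}
\item[(a)] Both $\Pb(f^i\in H_0|Q)$ and $\Pb(f^i\in H_*^{[\delta]}|Q)$ equal $b+o(a)$.
\item[(b)] $\Pb(h\circ f^i>u\,|Q)\le Ce^{-\gamma u}+a^3$ for all $u$.
\item[(c)] $\Pb(f^i\in H_*,\ f^j\in H_*\,|Q)\le Ca^2$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from \eqref{eq2} with $t=\delta$, because $C\delta^{-1}e^{AL-\gamma M}\le a^3$.

In (c) the event is empty if $j-i\le L$. Otherwise put $l=i+\lfloor L/2\rfloor$ and $t=a^{2/\kappa}$. The cells of $\cQ_l$ that meet $f^{-i}H$ lie in $f^{-i}H^{[t]}$, so their total probability in $Q$ is at most $2a$. On a cell of $\cQ_l$ of height at most $\gamma L/(4A)$, the event $f^j\in H$ has probability at most $\mu(H^{[t]})+Ct^{-1}e^{-\gamma L/4}\le2a$. By (b), the higher cells have total probability at most $2a^3$.
\end{proof}

\part{Hausdorff Dimension of Non-Escaping Sets}

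\section{The Upper Bound}

In this section only, $\psi$ denotes a majorant with $\int\psi\,d\mu<\lambda+\tau$. In the smooth case it is a majorant on $TX$. Put
$$
s:=(1-\sqrt\tau)\,b/\lambda,\qquad G_n:=\{x:f^jx\notin H_0^{[\delta]}\text{ for }0\le j<n\}.
$$

\begin{lem}\label{sum}
For every leaf and every $Q_0\in\cQ_0$,
$$
\sum_{n\ge0}\E\big(\one_{G_n}e^{sS_n\psi}\,\big|Q_0\big)\le C'e^{h_0(Q_0)} .
$$
\end{lem}

\begin{proof}
Let $A_1=2A/\gamma$ and $\omega=2(A_1+1)s\sup\psi$, so that $\omega=o(1)$. Suppose that $Q\in\cQ_n$ and $t\ge\max\{1,A_1h_n(Q)\}$. Then $h\circ f^{n+t}\le Ct$ on $Q$ by (S3). Also $\Pb(h\circ f^{n+t}>u|Q)\le Ce^{-\gamma u}+Ce^{-\gamma t/2}$ by \eqref{eq2}. Integrating against $\omega e^{\omega u}du$ over $[0,Ct]$ gives
\begin{equation}\label{height}
\E\big(e^{\omega h\circ f^{n+t}}-1\,\big|Q\big)\le C\omega .
\end{equation}

Give $Q\in\cQ_n$ the weight
$$
w(Q):=\m(Q)\exp\big(s\max_QS_n\psi+\omega h_n(Q)\big).
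$$
Let $t=N$ if $Q$ is low, and $t=\lceil A_1h_n(Q)\rceil$ otherwise. The \emph{successors} of $Q$ are the cells of $\cQ_{n+t}$ that lie in $Q$ and meet $G_{n+t}$. We claim that their total weight is at most $e^{-s}w(Q)$.

If $Q$ is not low, then $st\sup\psi\le\omega h_n(Q)/2$. By \eqref{height} the ratio of weights is at most $(1+C\omega)e^{-\omega L/2}\le e^{-s}$.

Let $Q$ be low. A cell of $\cQ_{n+N}$ that meets $f^{-j}H_0$, with $n+M\le j\le n+N-M$, lies in $f^{-j}H_0^{[\delta]}$ and is not a successor. By Lemma~\ref{moments} and Bonferroni's inequality, such cells have probability at least $\tau-C\tau^2$ in $Q$. Moreover $0\le sS_N\psi\le C\tau$, and \eqref{eq1} gives
$$
\E(sS_N\psi\circ f^n|Q)\le\tau-\tau^{3/2}+C\tau^2 .
$$
Together with \eqref{height}, this bounds the ratio of weights by
$$
(1-\tau)+(\tau-\tau^{3/2})+C\tau^2+o(1)\le e^{-s}.
$$
The claim is proved.

The total weight of $Q_0$ and all its descendants is therefore at most $C'w(Q_0)$. For a descendant $Q\in\cQ_n$ with step $t$, the integrals of $e^{sS_{n'}\psi}$ over $Q$, for $n\le n'<n+t$, add up to at most $C'w(Q)$, since $te^{st\sup\psi}\le C'e^{\omega h_n(Q)}$. Every point of $Q_0\cap G_{n'}$ lies in such a cell, and the lemma follows.
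\end{proof}

\begin{prop}\label{upper}
Every bounded subset of $K(H)\cap W$, in the metric of the leaf $W$, has upper box dimension at most $d-s$. In the smooth case, every bounded subset of $K(H)$ has upper box dimension at most $\dim X-s$.
\end{prop}

\begin{proof}
The argument is the same in $W$ and in $X$. Let $x\in K(H)$. There is $c_1>0$, depending on $r$ and $\tau$, such that all $y$ in the ball of radius $c_1e^{-S_n\psi(x)}$ about $x$ satisfy
$$
\dist(f^jx,f^jy)\le\delta e^{-\sigma(n-j)}\qquad(0\le j\le n).
$$
Indeed, if this holds at all times before $j$, then $S_j\psi$ has bounded oscillation on the ball. So $\|Df^j\|\le C'e^{S_j\psi(x)}$ there, with $C'$ independent of $c_1$. Since $\psi\ge\sigma$, this gives the estimate at time $j$.

Let $\ep$ be small and let $y$ be within $\ep$ of $x$. Take the largest $n$ with $c_1e^{-S_n\psi(x)}\ge\ep$. Then $y\in G_n$ and $e^{S_n\psi(y)}\ge1/(C'\ep)$. Hence $\sum_n\one_{G_n}e^{sS_n\psi}\ge(C'\ep)^{-s}$ on the $\ep$-neighbourhood of $K(H)$. By Lemma~\ref{sum} this sum is locally integrable on $W$, and in the smooth case also on $X$. So a bounded part of the neighbourhood has volume $O(\ep^s)$.
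\end{proof}

\section{The Lower Bound, I: A Cantor Set of Regular Orbits}\label{sec:tree}

We return to the majorant $\psi$ of Section~\ref{sec:lam}. Assume that $30\tau<\sigma$. If $\cE$ has a second Lyapunov exponent $\lambda'<\lambda$, assume also that $4\tau<\lambda-\lambda'$. Call $v\in\cE_x$ \emph{fast} if $|v_N|>e^{(\lambda-\tau)N}|v|$.

\begin{dfn}
A point $x\in X$ is \emph{regular} if:
\begin{itemize}
\item[(R1)] $h(x)\le L$, and $f^jx\notin H$ for $|j|\le M$;
\item[(R2)] $S_{j-i}\psi(f^ix)\le(\lambda+\sigma/4)(j-i)+\tau N$ for $0\le i\le j\le N$;
\item[(R3)] $\cE_x$ contains a fast vector;
\item[(R4)] for every fast $v\in\cE_x$ and all $N\le i\le j\le3N$, we have $|v_j|>e^{\lambda(j-i)-\tau N}|v_i|$, and moreover $\Gamma_v(i,j)\le L$ if $f^jx\in H$.
\end{itemize}
The set of points that are not regular is denoted by $\Irr$.
\end{dfn}

\begin{lem}\label{regular}
There is a constant $D$, independent of $\tau$ and $r$, such that $\mu(\Irr^{[e^{-DN}]})=o(1)$.
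\end{lem}

\begin{proof}
Consider the stronger conditions obtained by replacing $L$ by $L/2$, $H$ by $H^{[\delta]}$ and $\tau$ by $\tau/2$, except that (R4) is now required for all $v$ with $|v_N|>e^{(\lambda-2\tau)N}|v|$. We first show that they hold outside a set of measure $o(1)$.

For (R1) this follows from $Ma\to0$. For (R2) and (R3) it follows from the theorems of Birkhoff and Oseledets, since $N\to\infty$.

For (R4), take a unit vector $v$ as above and write $v=u+u'$, where $u\in\cE_x^1$ and $u'$ lies in the sum of the other Oseledets spaces. For a.e.\ $x$, uniformly in $v$ and in $j\le3N$,
$$
|u_j|=e^{\lambda j+o(N)}|u|,\qquad |u'_j|\le e^{\lambda'j+o(N)} .
$$
So for large $N$ we have $|u|\ge e^{-3\tau N}$, and $|u_j'|\le|u_j|/3$ for $N\le j\le3N$. This gives the growth estimate, and also $\Gamma_v(i,j)\le2R(f^jx)$. By (H1) and (H4), the set of $x$ such that $f^jx\in H^{[\delta]}\cap\{R>L/4\}$ for some $0\le j\le3N$ has measure $(3N+1)\,o(a)=o(1)$.

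Now let $x$ satisfy the stronger conditions and let $\dist(x,y)\le2e^{-DN}$. If $D$ is large, then $\dist(f^jx,f^jy)\le e^{-N}$ for $|j|\le3N$. By (S2), if $v\in\cE_y$ is a unit vector and $w$ is its projection to $\cE_x$, then also $|v_j-w_j|\le e^{-N}$ for $0\le j\le3N$. Since $|v_j|\ge1$, it follows that $y$ is regular.
\end{proof}

Fix a leaf $W$ and a non-empty open set $O\subset W$. Put $\cF_k:=\cQ_{kN}$, and call its elements cells of \emph{level} $k$. Fix an integer $J$, independent of $\tau$ and $r$, such that $\sigma J$ and $\gamma J$ exceed $D+1+\log C_f$, where $C_f$ bounds the Lipschitz constant of $f$ on $X$ and on the leaves.

A cell of level $k\ge J$ is \emph{bad} if it contains a point $x$ with $f^{(k-J)N}x\in\Irr$. Let $B_k$ be the union of the bad cells of level $k$. The image of $B_k$ under $f^{(k-J)N}$ lies within $e^{-DN}/2$ of $\Irr$. So \eqref{eq2} gives, for every low cell $Q$ of level $k$,
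\begin{equation}\label{badprob}
\Pb(B_l|Q)\le\eta:=\mu(\Irr^{[e^{-DN}]})+N^{-1}=o(1)\qquad(l\ge k+2J).
\end{equation}
The same bound holds for an arbitrary cell $Q$ once $l$ is large enough.

Estimate \eqref{badprob} acts only after a delay of $2J$ levels. To avoid all bad cells we therefore look ahead. Put $\vartheta:=\eta^{1/(2J)}$ and, for $Q\in\cF_k$,
$$
\Phi_k(Q):=\sum_{i=0}^{2J-1}\vartheta^{-i}\,\Pb(B_{k+i}|Q).
$$
Call $Q$ \emph{safe} if $\Phi_k(Q)<1$. A safe cell is not bad. It is low, because $\Pb(B_{k+J}|Q)<1$ shows that $f^{kN}Q$ contains a regular point. By \eqref{badprob}, a safe cell satisfies
\begin{equation}\label{safe}
\E(\Phi_{k+1}|Q)\le\vartheta\Phi_k(Q)+\vartheta^{1-2J}\eta\le2\vartheta .
\end{equation}

Take a cell $Q_0\subset O$. For large $k_0$ we have $\E(\Phi_{k_0}|Q_0)\le2J\vartheta<1$, so $Q_0$ contains a safe cell of level $k_0$. Declare one such cell \emph{selected}. If $Q\in\cF_k$ is selected, select all safe cells of level $k+1$ in $Q$ that are disjoint from $f^{-j}H_*$ for all $j$ with $kN+M\le j\le(k+1)N-M$. Let $E_k$ be the union of the selected cells of level $k$.

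\begin{lem}\label{tree}
For every selected $Q\in\cF_k$ we have $\Pb(E_{k+1}|Q)\ge\alpha:=1-\tau-\tau^2$. Moreover, if $x\in\bigcap_kE_k$, then $f^jx\notin H$ for all $j\ge k_0N-M$.
\end{lem}

\begin{proof}
A cell of level $k+1$ that meets $f^{-j}H_*$, with $j$ in the stated range, lies in $f^{-j}H_*^{[\delta]}$. By Lemma~\ref{moments}(a) and \eqref{safe}, the cells that are not selected have probability at most $N(b+o(a))+2\vartheta=\tau+o(1)$.

If $x\in\bigcap E_k$, then $f^{kN}x$ is regular for all $k\ge k_0$. By (R1) the orbit does not visit $H$ within $M$ steps of these times. If it visited $H$ between $kN$ and $(k+1)N$, then the last such visit would be a visit to $H_*$. The selection excludes this.
\end{proof}

\begin{rem}\label{start}
Suppose that $Q_0\in\cQ_0$ is fixed as $r\to0$, and that
$$
\Pb\big(f^j\in H^{[\delta]}\text{ for some }0\le j<M\,\big|Q_0\big)=o(1).
$$
Then $Q_0$ is low and we may take $k_0=2J$. By \eqref{eq2}, the cells of level $k_0$ that are unsafe or meet some $f^{-j}H$ with $0\le j\le k_0N-M$ have probability at most $C\tau+o(1)<1$. Choosing the first selected cell among the others gives $\bigcap E_k\subset K(H)$.
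\end{rem}

We now choose the lines. Take $x_*\in\bigcap E_k$. By (R3) there is a unit vector $v\in\cE_{x_*}$ such that $v_{k_0N}$ is fast. Extend $v$ to a $C^1$ vector field $V$ near $x_*$, by projecting a constant field in a chart onto $\cE$. Fix $C^1$ flow box coordinates near $x_*$ in which $V$ is a coordinate vector $\mathbf e$. A \emph{line} is a segment parallel to $\mathbf e$ in these coordinates, and $|\cdot|$ applied to a set denotes Lebesgue measure in these coordinates. Put
$$
V_j(x):=D_xf^jV(x),\qquad R_j(x):=R_j(V(x)).
$$
Fix a selected cell $Q_*\ni x_*$ so small that it lies in the interior of the flow box and $V_{k_0N}$ is fast on all of $Q_*$. From now on ``large $k$'' may depend on all these choices.

\begin{lem}\label{growth}
Let $k$ be large, let $x\in Q_*$, and suppose that $f^{iN}x$ is regular for $k_0\le i\le k$. Then
\begin{itemize}
\item[(a)] $|V_{kN}(x)|\ge e^{(\lambda-2\tau)kN}$ and $R_{kN}(x)\le e^{4\tau N}$;
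\item[(b)] $R_j(x)\le L$ whenever $kN\le j\le(k+1)N$ and $f^jx\in H$.
\end{itemize}
\end{lem}

\begin{proof}
By (R4) and induction, $V_{iN}(x)$ is fast for $k_0\le i\le k$. This gives the first estimate.

Write $\Gamma=\Gamma_{V(x)}$. Apply (R2) and (R4) in each block $[iN,(i+1)N]$ and multiply. For $(k_0+1)N\le l\le j\le(k+1)N$ we obtain
$$
\Gamma(l,j)\le\exp\big(-(\sigma/4-2\tau)(j-l)+4\tau N\big).
$$
This is at most $e^{4\tau N}$, and at most $1$ if $j-l\ge N$. If $l<(k_0+1)N$ and $j\ge kN$, then $\Gamma(l,j)\le1$ for large $k$, by multiplicativity. This proves (a). It also reduces (b) to the indices $l\in[j-N,j]$, and these are covered by (R4) at the point $f^{(k-2)N}x$.
\end{proof}

\begin{lem}\label{flow}
Let $x\in Q_*$, let $j$ be large, and let $tR_j(x)$ be less than a small constant. On the leaf ball of radius $10t$ about $f^jx$, the field $f^j_*V$ has Lipschitz constant at most $CR_j(x)|V_j(x)|$ in a chart. If $y,y'$ are within $d_j$-distance $5t$ of $x$ and $|s|\le3t/|V_j(x)|$, then
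$$
d_j(y+s\mathbf e,\,y'+s\mathbf e)\le Cd_j(y,y').
$$
\end{lem}

\begin{proof}
Lemma~\ref{dist} gives $R_j\le CR_j(x)$ on the preimage of the ball. Applied again at each point of this preimage, it gives the Lipschitz bound. The flow lines in question stay in the ball, and the last estimate is Gronwall's inequality.
\end{proof}

\section{The Lower Bound, II: Spreading the Hole along Lines}

Put $\rho:=e^{-5\tau N}$ and $\beta:=1-\tau+2\tau^{5/4}$. Partition each line into the maximal dyadic intervals whose images under $f^{kN}$ have length at most $\rho$. Denote this partition by $\cI_k$, and its element containing $y$ by $I_k(y)$. Then $\cI_{k+1}$ refines $\cI_k$. By Lemma~\ref{flow}, if $y\in Q_*$, $R_{kN}(y)\le e^{4\tau N}$ and $d_{kN}(y,y')\le\rho$, then
\begin{equation}\label{length}
\frac{\rho}{3|V_{kN}(y)|}\le|I_k(y')|\le\frac{2\rho}{|V_{kN}(y)|}.
\end{equation}

An interval $I\in\cI_k$ is \emph{thinned} if the intervals of $\cI_{k+1}$ that lie in $I$ and meet $E_{k+1}$ have total length at most $\beta|I|$. A cell of level $k+J$ is \emph{thinned} if $I_k(y')$ is thinned for all its points $y'$. The following proposition is the central step.

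\begin{prop}\label{sweep}
Let $Q\subset Q_*$ be a selected cell of large level $k$. Then the cells of level $k+J$ that are not thinned have probability at most $C\tau^{1/4}$ in $Q$.
\end{prop}

\begin{proof}
Put $n=kN$. The density of $\m$ in the flow box is continuous and positive, so for large $k$ it varies on $Q$ by a factor of at most $1+a$. We may therefore let $\Pb$ and $\E$ refer to normalized Lebesgue measure on $Q$, and still use Lemma~\ref{moments}.

\smallskip\noindent\emph{Step 1: counting visits.}
Let $Z$ be the set of $x\in Q$ that lie outside $B_{k+1}\cup\dots\cup B_{k+J}$ and satisfy $d_n(x,W\setminus Q)>3\rho$. Since $Q$ is safe, Lemma~\ref{cells}(c) gives $\Pb(Z)=1-o(1)$. Lemma~\ref{growth} applies to every point of $Z$. Put
$$
\cT:=\{j:n+6\tau N/\sigma\le j\le n+N-M\},\qquad
A_j:=Z\cap f^{-j}H_0,\qquad \cN:=\sum_{j\in\cT}\one_{A_j}.
$$
Let $\cN_1=\sum_{j\in\cT}\one_{H_0}\circ f^j$. By Lemma~\ref{moments}, $\E\cN_1\ge\tau-C\tau^2$ and $\E\,\cN_1(\cN_1-1)\le C\tau^2$. Since $\cN=\cN_1\one_Z$ and $\cN_1\le1+\cN_1(\cN_1-1)$, we get
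\begin{equation}\label{count}
\E\cN\ge\tau-C\tau^2,\qquad\E\,\cN(\cN-1)\le C\tau^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: spreading them.}
Let $\ell_j(x):=a^\kappa/|V_j(x)|$. For $x\in A_j$ we have $R_j(x)\le L$, so Lemma~\ref{flow} applies with $t=a^\kappa$. The segment $x+[0,\ell_j(x)]\mathbf e$ has $d_j$-length at most $2a^\kappa$. Its $d_n$-length is thus at most $e^{-6\tau N}=o(\rho)$, and it lies in $Q$. Spread the mass of each $x\in A_j$ uniformly over this segment. The resulting density is
$$
p_j(y):=\int_0^\infty\one_{A_j}(y-s\mathbf e)\,\frac{\one\{s\le\ell_j(y-s\mathbf e)\}}{\ell_j(y-s\mathbf e)}\,ds,
$$
and $\E p_j=\Pb(A_j)$.

Suppose that $x\in A_j$ contributes to $p_j(y)$. Every other contributing point $x'$ is within $d_j$-distance $4a^\kappa$ of $x$, so $\ell_j(x')=(1+o(1))\ell_j(x)$. All these points lie on the segment $y-[0,2\ell_j(x)]\mathbf e$. The image of this segment under $f^j$ is tangent to $\cE$, and its velocity is $V_j(x)$ up to a relative error $CLa^\kappa$. By (H3), the part of the segment in $f^{-j}H_0$ has length at most $2a^\kappa\ell_j(x)$. Hence
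\begin{equation}\label{sup}
p_j\le Ca^\kappa .
\end{equation}

\smallskip\noindent\emph{Step 3: a majorant of $p_j$ that is constant on cells.}
On each cell of $\cQ_{j+M}$ in $Q$, let $\hat p_j$ be the supremum of $p_j$ over all points within $d_j$-distance $e^{-\sigma M}$ of that cell. We claim that
\begin{equation}\label{hat}
\E\hat p_j\le b+o(a).
\end{equation}
Let $y$ lie in the cell and let $y'$ be within that distance of it. Suppose that $x'=y'-s\mathbf e\in A_j$ with $0\le s\le\ell_j(x')$, and put $x=y-s\mathbf e$. By Lemma~\ref{flow}, $d_j(x,x')\le Ce^{-\sigma M}$. So $x\in Q\cap f^{-j}H_*$, and $\ell_j(x)$ and $\ell_j(x')$ agree up to a factor $1+a$. Therefore
$$
\hat p_j(y)\le(1+a)\int_0^\infty\one_{Q\cap f^{-j}H_*}(y-s\mathbf e)\,\frac{\one\{s\le(1+a)\ell_j(y-s\mathbf e)\}}{\ell_j(y-s\mathbf e)}\,ds .
$$
Integrating in $y$ gives $\E\hat p_j\le(1+a)^2\,\Pb(f^j\in H_*)$, which proves \eqref{hat}.

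\smallskip\noindent\emph{Step 4: the variance.}
Let $i,j\in\cT$ with $j\ge i+2M$. The segment attached to $x\in A_j$ has $d_i$-length at most $e^{-\sigma M}$. So $p_i\le\hat p_i(x)$ on it, and
$$
\E(p_ip_j)\le\E\big(\hat p_i\cdot\one_{H_*}\circ f^j\big).
$$
On each low cell of $\cQ_{i+M}$, the event $f^j\in H_*$ has probability at most $b+o(a)$. The other cells have total probability $O(a^3)$, by Lemma~\ref{moments}(b). With \eqref{hat} this gives $\E(p_ip_j)\le b^2+o(a^2)$.

There are $O(NM)$ pairs with $|i-j|<2M$. By \eqref{sup} they contribute $O(NMa^{1+\kappa})=o(1)$ in total. So $p:=\sum_{j\in\cT}p_j$ satisfies $\E p^2\le\tau^2+o(1)$. Since $\E p=\E\cN$, \eqref{count} gives $\E(p-\tau)^2\le C\tau^3$. Hence the function
$$
F:=\big(|p-\tau|+\cN(\cN-1)\big)\one_Q
$$
satisfies $\E F\le C\tau^{3/2}$.

\smallskip\noindent\emph{Step 5: most intervals lose the right proportion.}
Apply the Hardy--Littlewood maximal inequality on each line. We find a set $Z'\subset Z$ with $\Pb(Z')\ge1-C\tau^{1/4}$, such that $F$ has average at most $\tau^{5/4}$ on every interval of a line that meets $Z'$.

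Let $y\in Z'$, and let $I\ni y$ be an interval whose length lies in the range \eqref{length}. Then $I\subset Q$, and $|V_n|$ is constant on $I$ up to a factor $1+o(1)$. Let $I^-$ be $I$ with its initial part of length $\tau|I|$ removed. The removed part has $d_n$-length at least $\tau\rho/4$, which exceeds that of any segment in Step~2. So all mass spread into $I^-$ comes from $I$, that is, $\int_I\cN\ge\int_{I^-}p$. Therefore
\begin{equation}\label{loss}
|I\cap\{\cN\ge1\}|\ge\int_I\big(\cN-\cN(\cN-1)\big)\ge\tau|I^-|-\int_IF\ge(1-\beta)|I| .
\end{equation}

\smallskip\noindent\emph{Step 6: passing to cells.}
It remains to show that a cell of level $k+J$ containing a point $y\in Z'$ is thinned. Let $y'$ be any point of this cell, and apply \eqref{loss} to $I=I_k(y')+(y-y')$. By Lemma~\ref{flow}, corresponding points of $I$ and $I_k(y')$ are at $d_n$-distance at most $Ce^{-\sigma JN}$. By the choice of $J$, their images stay $\delta$-close until time $n+N$. So a proportion at least $1-\beta$ of $I_k(y')$ lies in $\bigcup_{j\in\cT}f^{-j}H_0^{[\delta]}$.

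Since $\rho=o(\delta)$, an interval of $\cI_{k+1}$ that meets $f^{-j}H_0^{[\delta]}$, with $j\in\cT$, is contained in $f^{-j}H_*$. It is therefore disjoint from $E_{k+1}$. Thus $I_k(y')$ is thinned.
\end{proof}

\section{The Lower Bound, III: Mass Distribution}

\begin{prop}\label{lower}
We have $\HD\big(\bigcap_kE_k\big)\ge d-b\,(\lambda^{-1}+C\tau^{1/4})$.
\end{prop}

\begin{proof}
A \emph{path} is a decreasing sequence of selected cells of consecutive levels, starting at $Q_*$. Its endpoint is the unique point in all of them. Define a probability measure $\nu$ on paths by dividing the mass of each cell among its selected children in proportion to $\m$. By Lemma~\ref{tree}, the ratio $\nu/\m$ grows by a factor of at most $\alpha^{-1}$ at each level.

Call $k$ \emph{exceptional} for a path if its cell of level $k+J$ is not thinned. By Proposition~\ref{sweep}, for large $k$ the conditional probability of this event, given level $k$, is at most $C\alpha^{-J}\tau^{1/4}$. Apply the strong law for bounded martingale differences along each residue class modulo $J$. We obtain a number $\xi\le C\tau^{1/4}$ and a set $\Omega$ of paths with $\nu(\Omega)>0$, such that for all large $k$ every path in $\Omega$ has at most $\xi k$ exceptional indices below $k$.

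Let $B$ be a ball of small radius $\ep$ in the flow box coordinates, and put
$$
k_1:=\Big\lceil\frac{\log(1/\ep)}{(\lambda-2\tau)N}\Big\rceil,\qquad
k_2:=\Big\lceil\frac{2\log(1/\ep)}{\sigma N}\Big\rceil .
$$
Since $\lambda\ge\sigma$, we have $k_2\ge k_1+J$ for small $\ep$. Let $Y$ be the union of the cells of level $k_2$ of the paths in $\Omega$ that end in $B$. These cells have diameter $O(\ep^2)$, so $Y\subset2B$. By Lemma~\ref{growth}(a) and \eqref{length}, $|I_{k_1}(y)|\le\ep$ for all $y\in Y$.

Fix a line. For $I\in\cI_k$ let $t(I)$ be the number of $l\in[k_1,k)$ such that the interval of $\cI_l$ containing $I$ is thinned. For $k_1\le k\le k_2$ consider the sum
$$
\sum_{I\in\cI_k,\ I\cap Y\ne\emptyset}\beta^{-t(I)}|I|
$$
over intervals of this line. It does not increase with $k$, because $Y\subset E_{k+1}$ for $k<k_2$. For $k=k_1$ it is at most $6\ep$. For $k=k_2$ every term has $t(I)\ge k_2-k_1-\xi k_2-J$. Integrating over the lines that meet $2B$, we get
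$$
|Y|\le C\ep^d\beta^{k_2-k_1-\xi k_2}.
$$
So, up to a factor independent of $B$, the $\nu$-measure of the paths in $\Omega$ that end in $B$ is at most
$$
\alpha^{-k_2}|Y|\le C\ep^d\,\beta^{-k_1}\big(\beta^{1-\xi}/\alpha\big)^{k_2}\le C\ep^d\exp\big(\tau k_1+C\tau^{5/4}k_2\big).
$$
Since $\tau/N=(1+o(1))b$, the mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{upper}, Lemma~\ref{tree} and Proposition~\ref{lower}, for all small $r$ and for every non-empty open subset $O$ of every leaf,
$$
(1-\sqrt\tau)\,\frac b\lambda\le d-\HD(K^\infty(H)\cap O)\le s_1:=b\,(\lambda^{-1}+C\tau^{1/4}).
$$
As $\tau$ is arbitrary, the first formula follows.

In the smooth case $\HD(K(H))=\HD(K^\infty(H))$, and Proposition~\ref{upper} gives the upper bound. For the lower bound let $0<u<d-s_1$, and suppose that $K^\infty(H)$ has zero Hausdorff measure in dimension $u+\dim X-d$. Take a foliation box lying in the interior of a larger one. Cover its intersection with $K^\infty(H)$ by balls $B_i$ of radii $\ep_i$, with $\sum\ep_i^{u+\dim X-d}$ arbitrarily small.

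A plaque that meets $B_i$ has leaf volume at least $\ep_i^d/C$ in $2B_i$. So the plaques that meet $B_i$ have transverse measure $O(\ep_i^{\dim X-d})$. Thus the sum of $\ep_i^u$ over the balls that meet a given plaque has arbitrarily small mean. By Fatou's lemma, almost every plaque meets $K^\infty(H)$ in a set of dimension at most $u$. This contradicts the displayed estimate. Hence $\HD(K(H))\ge\dim X-s_1$.
\end{proof}

\part{Applications: Hyperbolic Systems, Homogeneous Flows and Diophantine Approximation}

In the applications we verify (S1) with an adapted Riemannian metric. The balls that define the holes are taken in the given metric. The two metrics are bi-Lipschitz equivalent, so dimensions are unaffected.

\section{Sparse Holes}

In this section we assume that $X$ is covered by foliation boxes, in which the conditional measures of $\mu$ on plaques are proportional to $\m$. This holds in all the examples below. Call the holes \emph{sparse} if they lie in a fixed compact set, $a\ge r^C$, and there are $\delta_2,C_1>0$ such that any two points of $H_r$ at leaf distance at most $\delta_2$ are at leaf distance at most $C_1r$.

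\begin{lem}\label{sparse}
Sparse holes satisfy {\rm(H3)}. For $1\le q\le L$ they satisfy
\begin{equation}\label{bq}
b=\mu\Big(H\setminus\bigcup_{j=1}^qf^{-j}H\Big)+O\big((e^{-\sigma q}+Lr)\,\mu(H^{[Cr]})\big).
\end{equation}
If $\cE=TW$ and $a\ge r^d/C$, they also satisfy {\rm(H4)}.
\end{lem}

Here and below, sparseness is understood to hold also for the enlarged holes $H_r^{[r]}$. This is automatic in the examples, where $H_r^{[r]}\subset H_{Cr}$.

\begin{proof}
Take $H_\flat=H$. If $\kappa$ is small, then $a^{1/\kappa}\le r$, and a curve as in (H3) spends time at most $Cr\le a^{2\kappa}$ in $H^{[r]}$.

In each leaf, $H$ splits into clusters of diameter at most $C_1r$, at mutual distance at least $\delta_2$. Let $B$ be the leaf ball of radius $C_1r$ about a point of a cluster. For each cluster that meets $f^jB$, take the ball of radius $t=\min\{\delta_2/3,e^{\sigma j}C_1r\}$ about a point of the intersection. These balls are disjoint and lie in $f^j(2B)$. The measure of each cluster is at most $Cr/t$ times that of its ball. Hence
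$$
\m(B\cap f^{-j}H)\le C(e^{-\sigma j}+r)\,\m(2B).
$$
Sum over clusters and integrate over plaques. This gives $\mu(H\cap f^{-j}H)\le C(e^{-\sigma j}+r)\mu(H^{[Cr]})$, and \eqref{bq} follows.

For (H4), we first show that for a.e.\ $x$ the function $R$ is bounded on the Oseledets regular points of every bounded subset of the leaf of $x$. Let $y$ be such a point, with $d_0(x,y)R(x)$ small. Map $\cE^1_x$ into $T_yW$ as follows: apply $Df^{-n}$, move the vector from $f^{-n}x$ to $f^{-n}y$ in a chart, and apply $Df^n$. By Lemma~\ref{dist}, a limit $\iota$ of these linear maps as $n\to\infty$ exists along a subsequence, and $|Df^{-i}\iota v|$ is comparable to $|Df^{-i}v|$ uniformly in $i\ge0$. So $\iota$ is injective with image in $\cE^1_y$, hence onto $\cE_y^1$. It follows that $R(y)\le CR(x)$.

By recurrence, $R(f^{-n}x)$ is bounded along a subsequence. Since $f^{-n}$ contracts the leaf and $R\circ f\le CR$, the assertion follows for all bounded subsets.

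Thus the set $Y_r$ of points $x$ such that $R\le|\log a|$ almost everywhere on the unit leaf ball about $x$ has measure $1-o(1)$. Cover the holes by finitely many foliation boxes with plaques of diameter less than $1$. Plaques that meet $Y_r$ contribute nothing to $\mu(H\cap\{R>|\log a|\})$. The other plaques have total measure $o(1)$, and on each of them $H$ has conditional measure at most $Cr^d\le Ca$.
\end{proof}

In the proofs of Theorems~\ref{t:exp}--\ref{t:hom} we have $\partial_tH_r\subset H_{r+Ct}\setminus H_{r-Ct}$, where $H_s=\emptyset$ for $s\le0$. So (H1) holds whenever $r\mapsto\mu(H_r)$ is H\"older continuous near $0$.

\section{Non-Escaping Sets for Expanding Maps and Anosov Diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
It is classical \cite{Vi} that $\mu$ has a positive Lipschitz density, and that
\begin{equation}\label{decay}
\Big|\int g\cdot\varphi\circ T^n\,d\vol-\int g\,d\vol\int\varphi\,d\mu\Big|\le Ce^{-\gamma n}\|g\|\sup|\varphi|
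\end{equation}
for Lipschitz $g$ and bounded measurable $\varphi$.

Let $f:X\to X$ be the natural extension, with the metric $\sum_{k\ge0}2^{-k}\dist(x_{-k},y_{-k})$ and the projection $\pi:X\to\cM$. The leaves are the path components of $X$, which cover $\cM$. Take $\cE=TW$. Conditions (S1)--(S3) are clear. If $\varphi$ is Lipschitz on $X$, then $\varphi\circ f^k$ is within $C2^{-k}\|\varphi\|$ of a function of $\pi(x)$. Taking $k=\lfloor n/2\rfloor$ and using \eqref{decay} gives (S4).

The holes $H_r=\pi^{-1}B(z,r)$ are sparse and satisfy (H1). Both $a$ and $\mu(H^{[Cr]})$ are comparable to $r^d$. So Lemma~\ref{sparse} gives (H3) and (H4).

Fix $q$ and let $r\to0$ in \eqref{bq}. If $z$ is not periodic, the first term equals $a$ for small $r$. Suppose that $z$ has prime period $p$. After rescaling by $1/r$, the map $T^p$ converges to $P=D_zT^p$. So the first term, divided by $a$, converges to the proportion of $w\in B$ such that $P^kw\notin B$ for $1\le k\le q/p$. Letting $q\to\infty$, we get $b/a\to\theta(z)>0$ in both cases. This proves (H2).

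On each leaf, $K^\infty(H)$ is the lift of $\bigcup_nT^{-n}K_z(r)$, which has the same dimension as $K_z(r)$. Theorem~\ref{main} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:anosov}]
Take the unstable foliation and $\cE=TW$. The bundle $TW$ is H\"older and the foliation is absolutely continuous \cite{An}. Condition (S4) is the exponential equidistribution of pieces of unstable leaves to the SRB measure; see for instance \cite{Do2}. So we have a smooth equidistributing expanding lamination. Let $H_r=B(z,r)$.

The conditional densities of $\mu$ are bounded, so $\mu(B(y,t))\le Ct^d$ for all $y$. The leaves are uniformly $C^2$, so near $z$ the function $\dist(z,\cdot)^2$ is uniformly strictly convex on each plaque, read in a chart. The set where it lies in a given interval of length $t$ thus has leaf volume at most $C\sqrt t$. This gives (H1).

By \cite{BPS}, the limit of $\log\mu(B(z,r))/\log r$ exists and is finite for a.e.\ $z$. At such points the holes are sparse and $\mu(H^{[Cr]})\le r^{-o(1)}a$. Condition (H4) holds for a.e.\ $z$ by the Besicovitch density theorem, applied to the sets $\{R\le k\}$.

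By the closing lemma, the set $\{x:\dist(x,f^jx)\le t\}$ lies within $Ct$ of the fixed points of $f^j$, of which there are at most $C^j$. Its measure is therefore at most $C^jt^d$. By the Borel--Cantelli lemma, for a.e.\ $z$ there is $C_z$ such that $\dist(z,f^jz)\ge C_z^{-j}$ for all $j\ge1$. So for some $c_z>0$ we have $H\cap f^{-j}H=\emptyset$ whenever $1\le j\le c_z\log(1/r)$. Now \eqref{bq}, with $q=\lfloor c_z\log(1/r)\rfloor$, gives $b/a\to1$, and Theorem~\ref{main} applies.
\end{proof}

\section{Non-Escaping Sets for Geodesic Flows}

\begin{proof}[Proof of Theorem~\ref{t:geo}]
Let $g_t$ be the geodesic flow on $X=T^1\cM$, and let $f=g_{t_0}$, where $4t_0$ is less than the injectivity radius. Take the strong unstable foliation, so that $d=n-1$, and take $\cE=TW$. The largest exponent of $f$ is $t_0\lambda$.

Only (S4) needs comment. Liverani \cite{Li} proved that the flow mixes H\"older functions exponentially fast, and (S4) follows by Margulis's thickening argument, which we recall. The weak stable foliation is H\"older and absolutely continuous, with H\"older Jacobians. So, if $g$ has small support and $t$ is small, there is a function $g^{(t)}$ on $X$ with the following properties. It is supported on the weak stable discs of radius $t$ through the support of $g$. Its H\"older norm is at most $Ct^{-C}\|g\|$. Projection along the discs sends $g^{(t)}\mu$ to $g\vol_W$. The discs have diameter $O(t)$ at all positive times. Hence the error in (S4) at time $j$ is at most $C(t+t^{-C}e^{-\gamma j})\|g\|\|\varphi\|$, and we take $t$ exponentially small in $j$.

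Let $H_r$ be the set of vectors whose geodesics meet $B(z,r)$ at some time in $[0,t_0]$. Then $K(H_r)=E_z(r)$. Small balls are convex, so Santal\'o's formula gives
$$
a=\frac{\vol B(z,r)}{\vol\cM}+t_0\,\frac{\omega_{n-1}\operatorname{area}(\partial B(z,r))}{n\omega_n\vol\cM}
\sim\frac{t_0\,\omega_{n-1}r^{n-1}}{\vol\cM}.
$$
In particular (H1) holds and $\mu(H^{[Cr]})\le Ca$.

The hole lies within $Cr$ of the compact embedded manifold $\Sigma=\{g_{-t}v:v\in T^1_z\cM,\ 0\le t\le t_0\}$. Non-zero unstable Jacobi fields never vanish, so $T\Sigma\cap TW=0$. The holes are therefore sparse, and Lemma~\ref{sparse} gives (H3) and (H4).

Fix $q$, and let $x\in H\cap f^{-j}H$ with $1\le j\le q$. One possibility is that $j=1$ and $fx$ has its foot point in $B(z,r)$. This has measure $O(r^n)$. Otherwise the geodesic passes through the ball twice in bounded time. It is then close to one of the finitely many geodesic loops at $z$ of bounded length, and this has measure $o(a)$. By \eqref{bq}, $b/a\to1$. Theorem~\ref{main} shows that the codimension is asymptotic to $a/(t_0\lambda)$.
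\end{proof}

\section{Non-Escaping Sets for Homogeneous Flows; Badly Approximable Matrices}

Let $G,\Gamma,g_t$ be as in Theorem~\ref{t:hom}, and let $f=g_{t_0}$ for some $t_0>0$. The leaves will be the orbits of a subgroup $U$, in one of two cases.
\begin{itemize}
\item[(i)] $U$ is the unstable horospherical subgroup of $g_1$.
\item[(ii)] $X=\SL_{m+n}(\R)/\SL_{m+n}(\Z)$, $g_t=\diag(e^{\alpha_1t},\dots,e^{\alpha_mt},e^{-\beta_1t},\dots,e^{-\beta_nt})$, and $U$ consists of the matrices $u_A=\left(\begin{smallmatrix}I&A\\0&I\end{smallmatrix}\right)$.
\end{itemize}
Choose a right invariant metric for which the eigenspaces of $\Ad g_1$ are orthogonal. Let $\cE$ be the line field given by an eigenvector of $\Ad g_1$ in the Lie algebra of $U$, with largest eigenvalue. In case (ii) we take the direction of the entry $A_{11}$, whose exponent under $g_1$ is $\alpha_1+\beta_1$. Then (S1) and (S2) hold, and in case (i) the system is smooth. We may take $\psi$ constant, equal to the largest exponent of $f$. Then $R\equiv1$, so (H4) always holds.

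The tail bound in (S3) is proved in \cite[\S5]{KM1}, and the flow is exponentially mixing \cite{KM1,KS}. In both cases $U$ has the effective equidistribution property; see \cite{KM2}, and \cite{KMi1} for the form used here. This property says that the left side of (S4) is at most $Ce^{-\gamma n}$ times $C^\ell$ norms of $g$ and $\varphi$, for a fixed $\ell$, provided that $n\ge C+C\log(1/r_0(x))$. Here $r_0(x)$ is the injectivity radius, and $r_0(x)\ge e^{-Ch(x)}/C$. For smaller $n$, (S4) is trivial if $A$ is large. Convolution at an exponentially small scale replaces the $C^\ell$ norms by Lipschitz norms. Thus (S4) holds.

\begin{proof}[Proof of Theorem~\ref{t:hom}]
(a) Take $t_0=1$ and $H_r=B(z,r)$. These holes are sparse and satisfy (H1). The limit $b/a\to\theta(z)>0$ follows from \eqref{bq}, exactly as for expanding maps. Apply Theorem~\ref{main}.

(b) Take $t_0$ small in terms of $z$, and let $H_r=\bigcup_{0\le t\le t_0}g_{-t}B(z,r)$. Then $K(H_r)$ is the set in the statement. The holes lie within $Cr$ of an embedded arc that is nowhere tangent to the leaves, so they are sparse. A short orbit segment enters a small ball at most once. So $a$ equals $\mu(B(z,r))$ plus $t_0$ times the flux of $\mu$ into the ball. This is a Lipschitz function of $r$, which gives (H1).

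Up to a set of measure $o(r^{n-1})$, the hole consists of the points $g_{-t}\exp(w)z$ with $0\le t\le t_0$, $w\perp Y$ and $|w|<r$. Hence
$$
a\sim t_0|Y|\,\omega_{n-1}r^{n-1}/\vol(X).
$$
The points whose single passage through the ball includes the time $t_0$ have measure $O(r^n)$. If $z$ is not periodic, there is no second passage in bounded time. If $z$ has least period $p$, then $g_{kp}\exp(w)z=\exp(\Ad(g_{kp})w)z$. So, up to measure $o(a)$, there is a passage near the time $t+kp$ exactly when $|P^kw|<r$, and there are no others in bounded time. Let $r\to0$ and then $q\to\infty$ in \eqref{bq}. We get $b/a\to\theta'(z)>0$. By Theorem~\ref{main} the codimension is asymptotic to $b/(t_0\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bad}]
We use case (ii), with $t_0=1$ and with $c$ in place of $r$. Put $k=m+n\ge3$, and view $X$ as the space of unimodular lattices in $\R^k$. Let
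$$
\Omega_c:=\{(u,v)\in\R^m\times\R^n:1\le|v|_\beta<e,\ |u|_\alpha|v|_\beta<c\}.
$$
This set is bounded and symmetric, and its volume is $2^kc$. Let $H_c$ be the set of lattices with a primitive vector in $\Omega_c$. The flow preserves $|u|_\alpha|v|_\beta$, and $g_1$ divides $|v|_\beta$ by $e$. Also $u_A\Z^k$ consists of the vectors $(Aq+p,q)$. Therefore
$$
A\in\Bad_{\alpha,\beta}(c)\iff u_A\Z^k\in K(H_c).
$$
If finitely many exceptions are allowed, then $u_A\Z^k\in K^\infty(H_c)$.

We use the mean value formulas of Siegel and Rogers \cite{Ro}. The mean number of primitive vectors in a Borel set $\Omega$ is $\vol(\Omega)/\zeta(k)$. The mean number of pairs $(w,w')\in\Omega\times\Omega'$ of primitive vectors with $w\ne\pm w'$ is $\vol(\Omega)\vol(\Omega')/\zeta(k)^2$. Primitive vectors come in pairs $\pm w$, and the sets $g_{-j}\Omega_c$ are disjoint. So
$$
a=\frac{2^{k-1}c}{\zeta(k)}+O(c^2),\qquad\mu(H_c\cap f^{-j}H_c)\le Cc^2\quad(j\ge1).
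$$
Thus $b/a\to1$, which gives (H2).

A lattice in $\partial_tH_c$ has a primitive vector within $Ct$ of $\partial\Omega_c$. This boundary lies in boundedly many uniformly Lipschitz graphs. So Siegel's formula gives (H1).

For (H3), fix a large ball $\Xi\subset\R^k$ about $0$. Let $H_\flat$ be the set of lattices that have a primitive vector in $\Omega_c$ with $|v_1|\ge c^{\alpha_1/2}$, and have at most $c^{-\alpha_1/4}$ primitive vectors in $\Xi$. The two mean value formulas give $\mu(H_c\setminus H_\flat)\le Cc^{1+\alpha_1/4}$.

A unit speed curve tangent to $\cE$ moves each lattice vector by $u_1\mapsto u_1\pm sv_1$, leaving the other coordinates fixed. Suppose that such a curve has length at most $1$ and meets $H_\flat^{[c]}$. At each time when it is in this set, the lattice has a bounded primitive vector with $|u_1|\le Cc^{\alpha_1}$ and $|v_1|\ge c^{\alpha_1/2}/2$. If $\Xi$ is large enough, at most $c^{-\alpha_1/4}$ vectors can play this role along the curve. Each does so for time at most $Cc^{\alpha_1/2}$. The total time is at most $Cc^{\alpha_1/4}$, and (H3) holds for small $\kappa$.

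By Theorem~\ref{main}, the codimension of $K^\infty(H_c)$ in the leaf of $\Z^k$ is asymptotic to $a/(\alpha_1+\beta_1)$. To obtain the same for $K(H_c)$, we check the hypothesis of Remark~\ref{start}. If $g_ju_A\Z^k\in H_c^{[\delta]}$, then there are $p$ and $q\ne0$ with $|q|_\beta\le3e^j$ and $|Aq+p|_\alpha\le2ce^{-j}$. There are at most $Ce^j$ such $q$. Each accounts for a subset of $[0,1]^{mn}$ of measure at most $Cce^{-j}$. Summing over $0\le j<M$ gives $CMc=o(1)$. So the Cantor set of Proposition~\ref{lower} can be placed in $\Bad_{\alpha,\beta}(c)$, and both assertions follow.
\end{proof}

\end{document}
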